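# The ground state of the McCulloch–Pitts neuron beyond capacity: continuous replica symmetry breaking and the edge of the stability gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spherical neuron that minimizes the number of wrongly stored random patterns, for every stability threshold $\kappa\ge0$ and every load $\alpha$ beyond capacity. The free energy of this system has recently been established rigorously, but the structure of its ground state has been known only from numerical work. We prove that the scaled order parameter function is smooth and strictly increasing on an interval of overlaps ending at $q=1$, where it diverges as $(1-q)^{-1/2}$. The local stabilities of all nearly optimal couplings have a common limit distribution, with a gap below $\kappa$. At the lower edge of the gap the density vanishes linearly if $\kappa>0$ and quadratically if $\kappa=0$. The first law confirms the finding of Györgyi and Reimann, and the second corrects it. Both follow from an exact sum rule, which also gives the weight of the Dirac peak at $\kappa$. Finally, the conjecture that the whole region beyond capacity is a classic Parisi phase is shown to fail for $\kappa\ge3$ and large $\alpha$.

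## I. Introduction and Overview

### A. Introduction

A neuron given more random patterns than it can store must sacrifice some of them. Györgyi [1], extending work with Reimann [2], described this regime by a variational free energy of Parisi's type. For the error measure that counts unstable patterns, numerical extremization led to the following picture at zero temperature:

1. There is continuous replica symmetry breaking (CRSB).
2. The distribution of local stabilities has a Dirac peak at the threshold $\kappa$ and a gap below it.
3. Its density vanishes linearly at the lower edge of the gap.

It was further conjectured in Ref. [1] that the order parameter function (OPF) always increases on a single interval, which is the phase called SG-I.

The variational formula is now a theorem [7]. It does not, however, say what the extremizer looks like. It does not even imply that the scaling parameter $\eta$, which fixes the width of the gap, is positive.

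Here we settle these questions. Statements 1 and 2 hold for all $\kappa\ge0$ and all loads beyond capacity. Statement 3 holds for $\kappa>0$. It fails in the original storage problem $\kappa=0$, where the law is quadratic. The SG-I conjecture is false in general. No expansion in the load or in the distance from capacity enters the proofs of the positive results.

### B. Overview

Section II recalls earlier work. Section III defines the model and states the results. In Section IV the stationarity conditions are turned into a sum rule. Section V shows that the gap is open, and Section VI finds the behavior at its edge. Section VII proves CRSB and treats large and negative thresholds. Appendix A lists abbreviations, Appendix B connects the variational problem to the finite neuron, and Appendix C proves an inequality needed in Section VII.

## II. Earlier Results on Neurons and Spin Glasses

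### A. Pattern storage by a single neuron

The statistical mechanics of storage goes back to Gardner and Derrida [3]. Below capacity their solution was proved for $\kappa\ge0$ by Shcherbina and Tirozzi [4]. Beyond capacity, replica calculations found every finite-step solution unstable [5], and Stojnic [6] obtained rigorous bounds.

The free energy of Refs. [1,2] was proved for bounded continuous potentials in Ref. [7]; see Ref. [8] for an account of related proofs. Its zero temperature form for general potentials, and a description by martingale controls, were discussed by Montanari and Zhou [9].

Power laws for gaps and forces are known in other regimes. They were predicted at negative thresholds for quadratic and linear costs [10]. Limiting gap and force laws at the capacity point for $\kappa=-1$ are established in Ref. [11]. These works do not treat the error-counting ground state beyond capacity.

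### B. Sherrington–Kirkpatrick model

In the Sherrington–Kirkpatrick (SK) model, the linear vanishing of the local field density and the scaling $(1-q)^{-1/2}$ belong to the physical theory of Sommers and Dupont and of Pankov [12]. Auffinger, Chen, and Zeng [13] proved that the zero temperature OPF has infinitely many steps. CRSB was proved at positive temperature by Lopatto [14], and at zero temperature in Ref. [15].

Appendix C builds on the last two works. Their crossing argument concerns stationary points of the mean squared susceptibility. For $\kappa=0$ we need convexity also where that quantity decreases, and we extend the argument accordingly.

## III. The Ground State of Pattern Storage

### A. The model

Let $\mathbf S^1,\dots,\mathbf S^M$, with $M=\lfloor\alpha N\rfloor$, be independent standard Gaussian vectors in $\mathbb R^N$. The prescribed outputs are absorbed in their signs. For couplings with $|\mathbf J|^2=N$, the local stabilities and the error per pattern are

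$$\Delta^\nu=N^{-1/2}\,\mathbf J\cdot\mathbf S^\nu,\qquad \varepsilon_N(\mathbf J)=M^{-1}\#\{\nu:\Delta^\nu<\kappa\}.$$

With $B$ a standard Brownian motion, the capacity for $\kappa\ge0$ is $\alpha_c(\kappa)=1/\mathbb E(\kappa-B_1)_+^2$.

Throughout, $s=1-q$. A dot means $\partial_q$ and a prime means $\partial_y$. Positive constants $c,C$ may change from line to line, and $\asymp$ means that a ratio lies between two such constants.

### B. Variational free energy

Call $(\xi,\eta)$ *admissible* if $\eta>0$ and $\xi:[0,1)\to[0,\infty)$ is nondecreasing, right-continuous, and integrable. In the notation of Ref. [1], $\xi$ is the scaled OPF $\beta x(q)$ and $\eta=\beta(1-q_{(1)})$. Let $\Sigma\subset[0,1)$ be the support of $d\xi$, with $\xi(0^-)=0$. Put

$$D(q)=\eta+\int_q^1\xi,\qquad y_0=\kappa-\sqrt{2\eta},\qquad h=\sqrt{2/\eta}.$$

Parisi's partial differential equation (PPDE) and the functional to be minimized are

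$$\dot\varphi+\tfrac12\varphi''+\tfrac12\xi\varphi'^2=0,\qquad \varphi(1,y)=\Big[1-\frac{(\kappa-y)_+^2}{2\eta}\Big]_+,\tag{3.1}$$

$$\Psi[\xi,\eta]=\varphi(0,0)+\frac1{2\alpha}\int_0^1\frac{dq}{D(q)}.\tag{3.2}$$

Thus $\varphi=1-f$ in terms of the field $f$ of Ref. [1]. The slope of $\varphi(1,\cdot)$ jumps from $0$ to $h$ at $y_0$.

Write $m=\varphi'$, $\chi=\varphi''$, and $\sigma=1+D\chi$. Let

$$dY_q=\xi(q)\,m(q,Y_q)\,dq+dB_q,\qquad Y_0=0,$$

and let $P(q,y)$ be the density of $Y_q$. Fields under an expectation are evaluated at $(q,Y_q)$. Finally, define

$$\Delta=Y_1+\eta\,m(1,Y_1)=\begin{cases}\kappa&\text{if }y_0<Y_1<\kappa,\\ Y_1&\text{otherwise.}\end{cases}$$

### C. Main results

**Theorem 1.** *Let $\kappa\ge0$ and $\alpha>\alpha_c(\kappa)$. Set $p=1$ if $\kappa>0$ and $p=2$ if $\kappa=0$. Then $\Psi$ attains its minimum at an admissible pair, and $\min\varepsilon_N\to1-\min\Psi$ in probability. Every minimizing pair has the following properties.*

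*(a) For some $q_*<1$, the function $\xi$ is infinitely differentiable on $(q_*,1)$, and there*

$$\xi(q)\asymp(1-q)^{-1/2},\qquad \dot\xi(q)\asymp(1-q)^{-3/2}.$$

*(b) Let $\mathbf J_N$ be any pattern-dependent couplings with $\varepsilon_N(\mathbf J_N)-\min\varepsilon_N\to0$ in probability. The empirical distribution of their stabilities converges weakly, in probability, to the law of $\Delta$. This law has no mass in $(y_0,\kappa)$. It is absolutely continuous except for an atom at $\kappa$ of weight*

$$\frac1\alpha-\kappa\,\eta\,m(0,0).$$

*The weight is exactly $1/\alpha$ for $\kappa=0$ and is smaller for $\kappa>0$.*

*(c) The density $\rho$ of this law is continuous on $(-\infty,y_0)$, and*

$$\rho(y)\asymp(y_0-y)^p\qquad\text{as }y\uparrow y_0.$$

The second result shows where this description stops.

**Theorem 2.** *(a) If $\kappa\ge3$ and $\alpha$ is sufficiently large, depending on $\kappa$, then $\Sigma$ is not an interval for any minimizer.*

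*(b) If $\kappa<0$, then $\Psi$ has no minimizer with $\eta>0$.*

### D. Properties of the PDE-s

We use the standard theory of the PPDE with Lipschitz terminal data [16]. The solution is smooth in $y$ for $q<1$. It depends continuously on the terminal data and on $\xi\in L^1$, so identities and inequalities may be checked on step functions $\xi$. The difference of two solutions obeys a linear equation with drift $\xi(m_1+m_2)/2$. There is also the control formula

$$\varphi(0,0)=\sup_v\mathbb E\Big[\mathbf 1\Big\{B_1+\int_0^1\xi v+\eta v_1\ge\kappa\Big\}-\frac12\int_0^1\xi v^2-\frac\eta2v_1^2\Big],\tag{3.3}$$

where $v$ is adapted. Along $Y$, Itô's formula gives

$$dm=\chi\,dB,\qquad d(Y+Dm)=\sigma\,dB,$$
$$d\chi=-\xi\chi^2dq+\chi'dB,\qquad d\chi'=-3\xi\chi\chi'\,dq+\chi''dB.\tag{3.4}$$

The field $\sigma$ solves $\dot\sigma+\frac12\sigma''+\xi m\sigma'+\xi\chi\sigma=0$ with nonnegative terminal data. Hence $\sigma\ge0$, and so $1\ge\varphi(q,y+Dm)\ge\frac12Dm^2$. This gives

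$$0\le m\le\sqrt{2/D}\le h,\qquad \int_q^1\xi\sqrt{2/D}+\eta h\le2\sqrt{2D(q)}.\tag{3.5}$$

Let $\mathbb E_{q,y}$ refer to the process started from $y$ at time $q$, and define

$$n(q,y)=\mathbb P_{q,y}(\Delta<\kappa),\qquad a_\pm(q,y)=\mathbb E_{q,y}(\Delta-\kappa)_\pm.$$

Since $d\varphi=\frac12\xi m^2dq+m\,dB$,

$$1-\varphi=n+\tfrac12\,\mathbb E_{q,y}\Big[\int_q^1\xi m^2+\eta\,m(1,Y_1)^2\Big].\tag{3.6}$$

Girsanov's theorem and an integration by parts give

$$P(q,y)=\frac{e^{-y^2/2q}}{\sqrt{2\pi q}}\;\mathbb E\exp\int_{[0,q]}\big[\varphi(q,y)-\varphi(t,b_t)\big]\,d\xi(t),$$

where $b$ is a Brownian bridge from $0$ to $y$. Consequently, for $q\ge\frac12$,

$$P\ge c\,e^{-y^2}e^{-\xi(1-\varphi)},\qquad \big|(\ln P)'+y/q\big|\le h\xi,\qquad P\le C/D.\tag{3.7}$$

The last bound is the maximum principle for $DP$, whose equation has the zeroth order term $-\xi\sigma P\le0$. Its constant depends only on upper bounds for $D(0)$ and $1/D(\frac12)$. In particular, $Y_1$ has a bounded density.

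Two classical parabolic estimates will be needed [17].

**(P1)** Suppose $\dot u+\frac12u''+bu'=0$ on $[q,q+\ell^2]\times[y-\ell,y+\ell]$, and $|\partial_y^ib|\le C\ell^{-i-1}$ for $i<k$. Then $|\partial_y^ku(q,y)|\le C\ell^{-k}\sup|u|$. Applied inductively to $u=m$, this also supplies the bounds on the derivatives of our drifts.

**(P2)** On a cylinder of width $\ell$ and duration $\ell^2$ with drift bounded by $C/\ell$, nonnegative solutions of the Fokker–Planck equation obey the Harnack inequality. In the interior, up to the final time, they are at most a constant times their mean over the cylinder. The constants do not depend on $\ell$.

## IV. Stationarity and Its Consequences

### A. Stationarity conditions

In this section $\kappa$ is arbitrary, and $(\xi,\eta)$ minimizes $\Psi$ under the restriction $\xi\le L$, where $L\le\infty$. Define

$$\tau(q)=\int_0^qD^{-2},\qquad F(q)=\mathbb E\,m^2-\frac{\tau(q)}\alpha,\qquad G(q)=\int_q^1F.$$

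The function $F$ is continuous on $[0,1]$, and $\dot F=\mathbb E\chi^2-1/(\alpha D^2)$ for $q<1$. Linearization of the PPDE, with $\partial_\eta\varphi(1,y)=\frac12m(1,y)^2$, gives

$$2\,\delta\Psi=\int_0^1F\,\delta\xi+F(1)\,\delta\eta.$$

Therefore $F(1)=0$. Mass of $d\xi$ may be moved or deleted, so $G$ takes its minimum over $[0,1]$ at every point of $\Sigma$. Since $F(0)=m(0,0)^2>0$, the point $0$ is not a minimum. Hence

$$F=0\quad\text{and}\quad G\le0\qquad\text{on }\Sigma\cup\{1\}.\tag{4.1}$$

If $L=\infty$, mass may also be added, and so

$$G\ge0\ \text{ on }[0,1],\qquad G=0\ \text{ on }\Sigma.\tag{4.2}$$

### B. The sum rule

By (3.4), the differential of $\mathbb E\chi+1/(\alpha D)+\xi F$ is $F\,d\xi$, which vanishes. Thus

$$\mathbb E\chi+\frac1{\alpha D}+\xi F=\zeta\tag{4.3}$$

is constant. Combining this with the formula for $\dot F$ gives

$$\mathbb E[\sigma\chi]=\zeta+\frac d{dq}(DF).\tag{4.4}$$

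The left side is the derivative of $\mathbb E[(Y+Dm)m]$, whose value at $q=0$ is $D(0)F(0)$. Hence

$$\mathbb E[(Y+Dm)m]=\zeta q+DF.$$

At $q=1$ the field $m$ vanishes unless $\Delta=\kappa$. As $m$ is a martingale and $F(1)=0$, we find

$$\zeta=\kappa\,m(0,0).\tag{4.5}$$

The martingale $Y+Dm$ ends at $\Delta$, so it equals $\kappa+a_+-a_-$. We obtain the sum rule

$$D(q)F(q)=\zeta s+A_+(q)-A_-(q),\qquad A_\pm=\mathbb E[a_\pm m]\ge0.\tag{4.6}$$

This identity explains the two exponents. We shall find that $A_+\asymp s^{3/2}$ and $A_-\asymp\sqrt s\,P(q,y_0)$. On $\Sigma$ the left side vanishes. So $P(q,y_0)$ is of order $\sqrt s$ when $\zeta>0$, and of order $s$ when $\zeta=0$.

### C. An upper bound on $A_+$

For any fixed admissible pair and small $s$,

$$A_+(q)\le Cs^{3/2}.\tag{4.7}$$

To see this, put $u=y-\kappa$. The drift is nonnegative, so

$$m(q,y)\le\eta^{-1}\,\mathbb E(u+B_s)_-\le\eta^{-1}(u_-+\sqrt s).$$

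Let $B^*$ be the maximal modulus of the Brownian increment on $[q,1]$. Once $\int_q^1\xi\le\eta/2$, the total drift starting from $(q,y)$ is at most $\frac12(u_-+B^*+\sqrt s)$. Therefore

$$a_+\le\mathbb E\big(u+\tfrac12u_-+2B^*+\sqrt s\big)_+.$$

The product of the two expectations is $s$ times an integrable function of $u/\sqrt s$. Since $P$ is bounded, (4.7) follows.

## V. The Gap Is Open

From now until Section VII B we assume $\kappa\ge0$ and $\alpha>\alpha_c$. In this section constants depend only on $\alpha$ and $\kappa$, and not on $L$.

### A. Restricted minimizers

For $\xi=0$ we have $2\eta(\Psi-1)\to1/\alpha-1/\alpha_c<0$ as $\eta\to\infty$. We may therefore restrict attention to pairs with $\Psi\le1-c$. For these, $\int_0^1D^{-1}\le2\alpha$, and so $D\ge s/(2\alpha)$.

They also have $D(0)\le C$. Indeed, insert in (3.3) the control

$$v_q=\frac{\kappa+1}{D(0)}-\int_0^{\min(q,1-\epsilon)}\frac{dB}D.$$

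The final position is $\kappa+1+B_1-B_{1-\epsilon}$. Concavity gives $D(q)\ge sD(0)$, and hence

$$\varphi(0,0)\ge1-\epsilon-\frac{(\kappa+1)^2+\ln(1/\epsilon)}{2D(0)}.$$

For finite $L$, the bound $\int_0^1(\eta+Ls)^{-1}ds\le2\alpha$ keeps $\eta$ away from zero. A restricted minimizer thus exists by Helly's theorem. We now prove that every restricted minimizer, for $L\le\infty$, satisfies

$$\eta\ge c,\qquad \xi(q)\le Cs^{-0.65}.\tag{5.1}$$

### B. Two lower bounds

We first show that

$$D(q)\ge cs^{2/3}.\tag{5.2}$$

Only $q\ge\frac12$ needs proof. Let $b\ge q$ be the first point of $\Sigma\cup\{1\}$. By (4.1) and (3.5),

$$\tau(b)=\alpha\,\mathbb E\,m(b,Y_b)^2\le\alpha\,m(0,0)\sqrt{2/D(b)}\le CD(b)^{-1/2}.$$

Suppose $D(b)\ge D(q)/2$. Concavity gives $D(q-s)\le2D(q)$, so $\tau(b)\ge s/(4D(q)^2)$, and (5.2) follows.

Otherwise, since $\xi$ is constant on $[q,b)$,

$$\tau(b)\ge\frac{1/D(b)-1/D(q)}{\xi(q)}\ge\frac1{2\xi(q)D(b)}.$$

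Then $D(q)/s\ge\xi(q)\ge cD(q)^{-1/2}$, which is again (5.2).

Next, for small $s$,

$$A_+(q)\ge c\,s^{3/2}/D(q).\tag{5.3}$$

For $y\ge\kappa$ we have $a_+\ge\mathbb E(B_s)_+=c\sqrt s$. Equation (3.6) and the Cauchy–Schwarz inequality give

$$1-\varphi(q,\kappa)\ge\mathbb E\min\{1,(B_s)_-^2/(2D)\}\ge cs/D.$$

On the other hand, $1-\varphi(q,\kappa+1)\le\mathbb P(B_s<-1)$. Use the first bound in (3.7) on $[\kappa,\kappa+1]$, with $u=1-\varphi$ as the integration variable:

$$A_+\ge c\sqrt s\int_{\mathbb P(B_s<-1)}^{cs/D}e^{-\xi u}\,du.$$

Since $\xi s\le D\le C$, this proves (5.3).

### C. Decay of the undecided patterns

The quantity

$$U(q)=\mathbb E\,[n(1-n)]^{3/4}$$

measures how undecided the fate of a pattern still is at time $q$. We show that it decays rapidly where $\xi$ is large.

Along a plateau of $\xi$, the product $ne^{\xi\varphi}$ solves the backward heat equation. Its terminal value is $\mathbf 1\{y<y_0\}$. Passing a jump of $\xi$ backward multiplies it by a nonincreasing function that is at most $1$. Hence $ne^{\xi\varphi}$ is nonincreasing in $y$ and at most $1$:

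$$-n'\ge\xi mn,\qquad \xi\varphi\le\ln(1/n)\le(1-n)\big(1+\ln(1/n)\big).\tag{5.4}$$

Equations (3.5) and (3.6) give $1-n-\varphi\le\sqrt{2D}\,m$. Wherever $n\ge e^{1-\xi/2}$, we have $\varphi\le(1-n)/2$ by (5.4), and therefore

$$\frac{|n'|}{n(1-n)}\ge\frac{\xi m}{1-n}\ge\frac\xi{2\sqrt{2D}}.$$

Now $n$ is a martingale. By Itô's formula, the drift of $[n(1-n)]^{3/4}$ is at most

$$-\frac3{32}\,[n(1-n)]^{3/4}\Big(\frac{n'}{n(1-n)}\Big)^2.$$

Where $n<e^{1-\xi/2}$, the integrand of $U$ is below $3e^{-\xi/3}$. Thus, for $t\ge q$,

$$U(t)\le U(q)\exp\Big[-\frac{\xi(q)^2(t-q)}{100\,D(q)}\Big]+3e^{-\xi(q)/3}.\tag{5.5}$$

Small $U$ forces $F$ to be almost nonnegative. Let $q\ge\frac12$. By (3.5), $|\Delta-B_1|\le C$, and so $A_-^2\le C\,\mathbb E[nm^2]$. On the half-line where $1-n<\sqrt U$ we have $\int m\,dy\le\sqrt U$, because $\varphi\le1-n$. The rest of the line contributes at most $\sqrt U$ to $\mathbb E\,n$. With (3.5) and (3.7) this gives $\mathbb E[nm]\le C\sqrt U/D$, and hence $A_-\le CU^{1/4}/D$.

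The sum rule and (5.2) now give $-F\le CU^{1/4}s^{-4/3}$. We also have $-F\le\tau/\alpha\le Cs^{-1/3}$. The geometric mean of these bounds is

$$F(q)\ge-C\,U(q)^{1/8}s^{-5/6}.\tag{5.6}$$

### D. The uniform estimate

Let $q\in\Sigma$ with $s$ small, and suppose that $\xi(q)^2\ge D(q)s^{-1.3}$. Put $\delta=s^{1.28}$. By (5.2) and (5.5), $U$ is smaller than every power of $s$ on $[q+\delta,1)$. We split the integral $G(q)$ into three parts.

- On $[q,q+\delta]$ we use $F(q)=0$ and $\dot F\ge-C/D(q)^2$.
- On $[q+\delta,q+s/2]$ the sum rule, (5.3), and $A_-\le CU^{1/4}/D$ give $F\ge cs^{3/2}/D(q)^2$.
- On the remainder we use (5.6).

The result is

$$G(q)\ge\frac{c\,s^{2.5}-Cs^{2.56}}{D(q)^2}-O(s^{10})>0,$$

which contradicts (4.1).

Therefore $\xi^2\le CDs^{-1.3}$ on $\Sigma$; away from $q=1$ this follows from $\xi\le D/s$. The right side increases with $q$, while $\xi$ is constant between points of $\Sigma$. So the bound holds everywhere. Integrating it and using (5.2), we get

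$$cs^{1/3}\le\sqrt{D(q)}\le\sqrt\eta+Cs^{0.35}.$$

Since $0.35>1/3$, one sufficiently small fixed $s$ gives $\eta\ge c$. This proves (5.1).

Let $L\to\infty$. By (5.1), a subsequence of restricted minimizers converges in $L^1\times\mathbb R$ to an admissible pair. Bounded OPF-s are dense, so this pair minimizes $\Psi$. From here on we fix any unrestricted minimizer. It satisfies (4.2) and (5.1), and by (4.7) and (5.3),

$$\zeta s+A_+\asymp s^{(p+1)/2}.\tag{5.7}$$

## VI. The Lower Edge of the Gap

### A. Comparison with a wedge

Let $\bar\varphi$ solve the PPDE with the same $\xi$ and terminal value $h(y-y_0)_+$. Denote its derivatives by $\bar m$ and $\bar\chi$. Let $\bar P$ solve the Fokker–Planck equation with drift $\xi\bar m$ and $\bar P(0,\cdot)\equiv1$. Put

$$V=\xi m-(\ln P)',\qquad \bar V=\xi\bar m-(\ln\bar P)'.$$

The wedge problem is symmetric in a moving frame. Appendix C shows that

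$$|(\ln\bar P)'|\le\tfrac12h\xi,\qquad \bar V'\ge0.\tag{6.1}$$

The factor $\frac12$, absent from (3.7), will be essential.

The two terminal values differ by at most $(y-y_0)^2/(2\eta)$. The linear equation for the difference therefore gives

$$|\varphi-\bar\varphi|\le C\Big[(y-y_0)^2+s+\Big(\int_q^1\xi\Big)^2\Big].\tag{6.2}$$

We claim that $m-\bar m\to0$ as $(q,y)\to(1,y_0)$. By (5.1) and (P1), $|\chi|+|\bar\chi|\le Cs^{-0.65}$. If $|y-y_0|\le s^{0.34}$, the right side of (6.2) is $O(s^{0.68})$. A difference quotient with step $s^{0.665}$ then gives $m-\bar m=O(s^{0.015})$.

If $|y-y_0|>s^{0.34}$, write $m$ and $\bar m$ as expected terminal slopes. With probability tending to one, the paths move by only $O(s^{0.35})$ and do not cross $y_0$. Thus $|m-\bar m|\le|y-y_0|/\eta+o(1)$, which proves the claim.

Along plateaus $Pe^{-\xi\varphi}$ solves the heat equation, so $dV=(\frac12V''-VV')\,dq+m\,d\xi$. The same holds for $\bar V$. The difference $Z=V-\bar V$ satisfies

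$$dZ=\big(\tfrac12Z''-VZ'-\bar V'Z\big)\,dq+(m-\bar m)\,d\xi.$$

Since $\bar V'\ge0$, the Feynman–Kac formula gives

$$|Z(q,y)|\le\mathbb E|Z(q_1,X_{q_1})|+\mathbb E\int_{(q_1,q]}|m-\bar m|(t,X_t)\,d\xi(t).$$

Here $X$ runs backward from $(q,y)$ with drift $-V$. By (3.7), $|V|\le2|y|+2h\xi$, and $\xi$ is integrable. If $q_1$ is close to $1$, then $X$ stays close to $y$ with probability close to one.

We conclude that for every $\epsilon>0$ there is a neighborhood of $(1,y_0)$ in which

$$\big|(\ln P)'-(\ln\bar P)'\big|\le\epsilon\,\xi(q)+C_\epsilon.\tag{6.3}$$

### B. The sharp upper bound on the OPF

We show that

$$\xi(q)\le Cs^{-1/2}.\tag{6.4}$$

Otherwise there are points $q\in\Sigma$, tending to $1$, with $\xi(q)^2s\to\infty$. We may assume that $\xi\le2\xi(q)$ on $[q,q+\xi(q)^{-2}]$. If this fails, replace $q$ by the first point where $\xi\ge2\xi(q)$, and repeat. The total displacement is at most $\frac43\xi(q)^{-2}=o(s)$, and the procedure stops because $\xi$ is locally bounded.

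Call a term *negligible* if it is $O(s^k)$ for every $k$. By (5.1), it is negligibly likely that $Y$ moves by more than a fixed small $\epsilon$ after time $q$. Everywhere,

$$a_-\ge\sqrt{2\eta}\,n,\qquad m\le h(1-n).$$

For $|y-y_0|\le\epsilon$ we also have, up to negligible terms,

$$a_-\le Cn,\qquad m\ge(h-2\epsilon/\eta)(1-n).$$

Other values of $y$ contribute negligibly to $A_-$ and to $\mathbb E[n(1-n)]$. Thus, up to negligible terms,

$$A_-\asymp\mathbb E[n(1-n)]\qquad\text{at all times in }[q,1).\tag{6.5}$$

Define $y_*$ by $n(q,y_*)=\frac12$. The interval on which $n(1-n)\ge s^{10}$ shrinks to $y_0$. On that interval $m\ge0.9h(1-n)$. Hence (5.4), (6.1), and (6.3) give there

$$n(1-n)\le e^{-0.9h\xi|y-y_*|},\qquad P(q,y)\le P(q,y_*)\,e^{0.6h\xi|y-y_*|}.$$

Since $\frac34\cdot0.9>0.6$, it follows that $U(q)\le CP(q,y_*)/\xi+s^7$.

Conversely, (P1) with $\ell=1/\xi(q)$ gives $|n'|\le C\xi$, and so $\mathbb E[n(1-n)]\ge cP(q,y_*)/\xi$. Using (6.5), $F(q)=0$, and (5.7), we obtain

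$$U(q)\le CA_-(q)+Cs^7\le Cs^{(p+1)/2}.$$

Finally, $G(q)=0$. The sum rule and (5.5) therefore give

$$cs^{(p+3)/2}\le\int_q^1A_-\le\frac{Cs^{(p+1)/2}}{\xi(q)^2}+\text{negligible}.$$

This bounds $\xi(q)^2s$, a contradiction. So (6.4) holds.

### C. The density at the edge

Put $R(q)=P(q,y_0)$. The total drift after time $q$ is now $O(\sqrt s)$. Hence $a_-m\le Ce^{-c(y-y_0)^2/s}$ everywhere, and $a_-m\ge c$ for $|y-y_0|\le\sqrt s$. By (3.7) and (6.4),

$$P(q,y)\le CR(q)\,e^{C|y-y_0|/\sqrt s},\qquad P(q,y)\ge cR(q)\ \text{ for }|y-y_0|\le2\sqrt s.\tag{6.6}$$

It follows that $A_-\asymp\sqrt s\,R$. Moreover, (P2) and (6.6) give

$$R(t)\ge c_KR(q)\qquad\text{if }t>q\text{ and }\xi\le K/\sqrt s\text{ on }[q,t).\tag{6.7}$$

Apply (6.7) for $t\le q+s/2$. The inequality $G(q)\ge0$ yields

$$cs^{3/2}R(q)\le\int_q^1A_-\le Cs^{(p+3)/2}.$$

So $R\le Cs^{p/2}$ for all $q$ near $1$. On $\Sigma$, the condition $F=0$ gives $R\ge cs^{p/2}$.

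Fix $q_1$ close to $1$. For $q>q_1$, let $a$ be the last point of $\Sigma\cup\{q_1\}$ not exceeding $q$. The OPF is constant on $[a,q]$, so (6.4) and (6.7) give

$$c(1-a)^{p/2}\le R(q)\le Cs^{p/2}.$$

Thus $1-a\le Cs$. In particular, $\Sigma$ accumulates at $1$, and $R\asymp s^{p/2}$.

If $\xi(q)\le(Ks)^{-1/2}$, then (6.7) between $1-Ks$ and $q$ gives $s^{p/2}\ge c(Ks)^{p/2}$, with $c$ independent of $K$. This is false for a large fixed $K$. We have proved

$$R(q)\asymp s^{p/2},\qquad \xi(q)\asymp s^{-1/2}.\tag{6.8}$$

### D. The distribution of stabilities

On the intervals $(-\infty,y_0]$, $[y_0,\kappa]$, and $[\kappa,\infty)$, the terminal value (3.1) agrees with that of the respective exact solution

$$\varphi_i=0,\qquad \varphi_i=1-\frac{(y-\kappa)^2}{2D}-\frac12\int_q^1D^{-1},\qquad \varphi_i=1.$$

The diffusion representing $\varphi-\varphi_i$ moves by at most $C(\sqrt s+B^*)$. Together with (P1), this gives on the respective interval

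$$|\partial_y^k(\varphi-\varphi_i)|\le C_ks^{-k/2}\Big(\sqrt s\,e^{-c(y-y_0)^2/s}+s\,e^{-c(y-\kappa)^2/s}\Big).\tag{6.9}$$

Let $y=y_0-d$ with $d>0$ small. On the cylinder $[1-d^2,1]\times[y-d/2,y+d/2]$, the drift is at most $Cs^{-1/2}e^{-cd^2/s}\le C/d$. So $P$ is continuous there up to $q=1$, and $\rho(y)=P(1,y)$.

The Harnack inequality and (6.6) give $\rho(y)\ge cR(1-d^2/2)$. For the upper bound, note that after time $1-d^2$ the total drift is $O(d)$. By (6.6), the mass in each time section of the cylinder is then at most $Cd\,R(1-d^2)$. Hence (P2) gives $\rho(y)\le CR(1-d^2)$. With (6.8) this proves Theorem 1(c).

By (6.6) and (6.9),

$$D\,\mathbb E\chi=-\mathbb P(y_0<Y_q<\kappa)+O(R+\sqrt s).$$

Let $q\to1$ along $\Sigma$ in (4.3). We obtain $\mathbb P(\Delta=\kappa)=1/\alpha-\eta\zeta$. Together with (4.5) and Appendix B, this proves Theorem 1(b).

## VII. The CRSB State

### A. Absence of plateaus near $q=1$

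Put $\Lambda=\mathbb E[\sigma\chi]$. By (3.4), $\dot\Lambda=\Lambda_1$ almost everywhere, and $\dot\Lambda_1=\Lambda_2$ along plateaus, where

$$\Lambda_1=\mathbb E\big[D\chi'^2-2\xi\sigma\chi^2\big],$$
$$\Lambda_2=\mathbb E\big[D\chi''^2-12\xi D\chi\chi'^2+6\xi^2\sigma\chi^3-3\xi\chi'^2\big].$$

We claim that, for $q$ sufficiently close to $1$,

$$\Lambda_1(q)=0\quad\Longrightarrow\quad\Lambda_2(q)\ge cR(q)\,s^{-5/2}>0.\tag{7.1}$$

The corresponding integrals for the wedge are

$$I_0=\int\bar P\bar\chi^2,\qquad I_1=\int\bar P\big(\bar\chi'^2-2\xi\bar\chi^3\big),\qquad I_3=\int\bar P\bar\chi'^2,$$
$$I_2=\int\bar P\big(\bar\chi''^2-12\xi\bar\chi\bar\chi'^2+6\xi^2\bar\chi^4\big).$$

Appendix C proves, for every admissible $\xi$, that

$$I_1<\xi\,(\max\bar\chi)\,I_0\quad\Longrightarrow\quad48\,I_0I_2\ge I_3^2.\tag{7.2}$$

Let $\lambda=R/\bar P(q,y_0)$. The function $\bar\chi$ is nonnegative and has integral $h$. As in (6.9),

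$$|\partial_y^k\bar\chi|\le Cs^{-(k+1)/2}e^{-c(y-y_0)^2/s}.$$

With (6.1) and (6.8) this gives

$$\lambda I_0\asymp Rs^{-1/2},\qquad \lambda I_3\asymp Rs^{-3/2},\qquad \xi\max\bar\chi\ge c/s.\tag{7.3}$$

Split the expectations $\Lambda_1$ and $\Lambda_2$ at the midpoint of the gap.

*Left part.* On each window $|y-y_0|\le K\sqrt s$ we have $P/(\lambda\bar P)\to1$ by (6.3). There (6.2) and (P1) give $\partial_y^k(\varphi-\bar\varphi)=O(s^{1-k/2})$. This is smaller by a factor $\sqrt s$ than the scale $s^{(1-k)/2}$ of the fields. Outside the window, the Gaussian bounds on the fields dominate the exponential bounds on the densities. Hence the left parts are

$$D\lambda I_1+o(Rs^{-3/2}),\qquad D\lambda I_2+o(Rs^{-5/2}).$$

*Right part.* By (6.9), $\chi$ is bounded, and $|\sigma\chi|+\sqrt s\,|\chi'|\le Ce^{-c(y-\kappa)^2/s}$. Drop the nonnegative first terms of $\Lambda_1$ and $\Lambda_2$. The right parts are then at least $-C$ and $-C/s$, respectively. Since $R\ge cs$, these are absorbed in the error terms above.

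If $\Lambda_1=0$, it follows that $I_1\le o(I_0/s)$. By (7.3), the hypothesis of (7.2) holds. Hence $\lambda I_2\ge cRs^{-5/2}$, which proves (7.1).

Suppose now that $(a,b)$ is a plateau close to $1$, with $a,b\in\Sigma$. The function $G$ is nonnegative and vanishes at $a$ and $b$. So there are $a<t_1<t_2<b$ with $F(t_1)\le0\le F(t_2)$. Also $F(a)=F(b)=0$.

The derivative of $DF$ is therefore $\le0$, $\ge0$, and $\le0$ at three successive points. By (4.4), $\Lambda$ has a local maximum inside the plateau. There $\Lambda_1=0$ and $\Lambda_2\le0$, contrary to (7.1). Since $\Sigma$ accumulates at $1$, it contains an interval $(q_*,1)$.

On this interval $F=0$, so $\Lambda=\zeta$, and almost everywhere

$$\xi=\frac{D\,\mathbb E\chi'^2}{2\,\mathbb E[\sigma\chi^2]}.$$

The estimates above give $\mathbb E[\sigma\chi^2]\asymp R/s$. The right side is thus continuous, and monotonicity of $\xi$ makes the identity hold everywhere. By Itô's formula, the right side is $C^{k+1}$ whenever $\xi$ is $C^k$. So $\xi$ is smooth.

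Differentiating $\Lambda_1=0$ gives $2\dot\xi\,\mathbb E[\sigma\chi^2]=\Lambda_2$. By (7.1) and (6.9), $\Lambda_2\asymp Rs^{-5/2}$. Hence $\dot\xi\asymp s^{-3/2}$, and Theorem 1 is proved.

### B. Large thresholds

Fix $\kappa\ge3$. Suppose that along a sequence $\alpha\to\infty$ there are minimizers whose support is an interval. By Theorem 1 it has the form $[q_0,1)$. Let $H(x)=\mathbb P(B_1>x)$.

The pair $\xi=0$, $\eta=\alpha^{-1/2}$ shows that $\limsup\min\Psi\le H(\kappa)$. Constant controls in (3.3) give $\Psi\ge H(\kappa-u)-u^2/(2D(0))$ for every $u$. Hence $D(0)\to0$. By (3.5) and (3.6),

$$H\Big(\frac{\kappa-y}{\sqrt s}\Big)\le\varphi(q,y)\le H\Big(\frac{\kappa-y-2\sqrt{2D(0)}}{\sqrt s}\Big).\tag{7.4}$$

The drift $\xi m\le\sqrt{2D}/s$ tends to zero. By (P1), locally uniformly in $q<1$,

$$\mathbb E\,m^2\to w(q)=\frac{e^{-\kappa^2/(1+q)}}{2\pi\sqrt{1-q^2}},\qquad \mathbb E\chi^2\to\dot w(q).$$

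The function $w$ is the $\dot W$ of the high temperature theory in Ref. [1].

On $[0,q_0)$ we have $\xi=0$, and at $q_0$ we have $F=\dot F=0$. Thus $\mathbb E\,m^2=q_0\,\mathbb E\chi^2$ at $q_0$. For $\psi(z)=\varphi(q_0,\sqrt{q_0}\,z)$ this says $\mathbb E\psi'^2=\mathbb E\psi''^2$ under the standard Gaussian measure.

In terms of normalized Hermite coefficients, $\sum k^2\psi_k^2=2\sum k\psi_k^2$. The Cauchy–Schwarz inequality gives $\mathbb E\psi'^2\le2\,\mathbb E\psi^2\le2$. This excludes $q_0\to1$, since by (7.4) $\psi$ would then tend to a step function.

A limit point $q_\infty<1$ of $q_0$ therefore satisfies $q_\infty\,\ell(q_\infty)=1$, where

$$\ell=\frac{\dot w}w=\frac{\kappa^2}{(1+q)^2}+\frac q{1-q^2}.$$

The product $q\ell(q)$ increases and $\ell(\frac12)\ge\frac{14}3$, so $q_\infty<\frac12$.

On $(q_\infty,1)$ the condition $\dot F=0$ gives $\sqrt\alpha\,D\to\dot w^{-1/2}$. This limit must be concave, because $D$ is. However,

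$$4\,\dot w^{1/2}\frac{d^2}{dq^2}\dot w^{-1/2}=\ell^2+\frac{3\dot\ell^2}{\ell^2}-\frac{2\ddot\ell}\ell.$$

At $q=\frac12$ we have $\ddot\ell=\frac83\ell+\frac{160}{27}$. With $\ell\ge\frac{14}3$, the right side is positive. This contradiction proves Theorem 2(a).

### C. Negative thresholds

Suppose that $\kappa<0$ and that an admissible minimizer exists. Then $\zeta<0$ by (4.5). Equations (4.6) and (4.7) give $DF\le\zeta s+Cs^{3/2}<0$ near $q=1$. So $G<0$ there, contrary to (4.2). This proves Theorem 2(b).

## VIII. Conclusions and Outlook

The ground state beyond capacity is governed by the constant $\zeta=\kappa\,m(0,0)$ in the sum rule.

- For $\kappa>0$, the peak at the threshold holds fewer patterns than there are synapses, and the density vanishes linearly at the edge of the gap.
- For $\kappa=0$, the two numbers agree to leading order, and the density vanishes quadratically.
- For $\kappa<0$, the scaling ansatz with $\eta>0$ has no minimizer.

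The linear law reported in Ref. [1] at $\kappa=\alpha=1$ is thus correct. The one read from the numerical solution at $\kappa=0$, $\alpha=3$ cannot persist up to the edge.

Our power laws are two-sided bounds, and we have not determined their amplitudes. We have also not shown whether $\Sigma$ is connected for small $\kappa\ge0$. Theorem 2(a) shows that a proof of connectedness would have to depend on the size of $\kappa$.

## Appendix A: Abbreviations

| Abbreviation | Meaning |
|---|---|
| CRSB | Continuous replica symmetry breaking |
| OPF | Order parameter function |
| PPDE | Parisi's partial differential equation, Eq. (3.1) |
| SG-I | Phase in which $\Sigma$ is an interval |
| SK | Sherrington–Kirkpatrick |

## Appendix B: From the free energy to the ground state

For a bounded reward $g$, define $\Psi^g$ as in (3.2), with terminal value

$$\sup_u\{g(u)-(u-y)^2/(2\eta)\}.$$

Then $\Psi=\Psi^{\theta_\kappa}$, where $\theta_\kappa=\mathbf 1_{[\kappa,\infty)}$.

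The main theorem of Ref. [7], rescaled by $\xi=\beta x$, reads as follows. Let $g$ be bounded and continuous, and let $d\mathbf J$ be the uniform probability measure on the sphere. Then, in probability,

$$\frac1{\beta M}\ln\int e^{\beta\sum_\nu g(\Delta^\nu)}d\mathbf J\to\inf_{\xi\le\beta}\Psi_\beta^g[\xi],$$

$$\Psi_\beta^g[\xi]=\varphi^g(0,0)+\frac1{2\alpha}\int_0^1\Big(\frac1{\int_q^1\xi}-\frac1{\beta s}\Big)dq.$$

Here $\varphi^g$ solves the PPDE with terminal value $g$.

**Lipschitz rewards.** Let $g$ also be Lipschitz. The operator norm of the pattern matrix is $O(\sqrt N)$. So $M^{-1}\sum_\nu g(\Delta^\nu)$ is Lipschitz in $\mathbf J/\sqrt N$, with bounded constant, with probability tending to one. The volume of a spherical cap then shows that its maximum differs from the left side above by $O(\beta^{-1}\ln\beta)$.

The integrand in $\Psi_\beta^g$ is nonnegative. Splitting the integral at $s=\beta^{-2}$ gives

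$$\Psi^g[\xi,1/\beta]\le\Psi_\beta^g[\xi]+C\beta^{-1}\ln\beta.$$

Conversely, given a bounded $\xi$ and $\eta>0$, replace $\xi$ by $\beta$ on $[1-\eta/\beta,1)$. By the Cole–Hopf formula and Laplace's method, the resulting $\Psi_\beta^g$ tends to $\Psi^g[\xi,\eta]$. Hence

$$\max_{\mathbf J}M^{-1}\sum_\nu g(\Delta^\nu)\to\inf\Psi^g\qquad\text{in probability}.\tag{B1}$$

**The step reward.** A shift of $\kappa$ translates $\varphi$. Nearly minimizing pairs have $1/D(0)\le4\alpha$, so $m(0,\cdot)\le\sqrt{8\alpha}$ by (3.5). Thus $\inf\Psi$ is continuous in $\kappa$. Inserting Lipschitz functions between $\theta_\kappa$ and $\theta_{\kappa\pm\delta}$ extends (B1) to $\theta_\kappa$. This gives the limit of $\min\varepsilon_N$.

**The stabilities.** Fix a minimizer $(\xi,\eta)$ and a bounded Lipschitz function $\psi$. Approximation from above and (B1) give, for every real $t$,

$$\max_{\mathbf J}M^{-1}\sum_\nu(\theta_\kappa+t\psi)(\Delta^\nu)\le\Psi^{\theta_\kappa+t\psi}[\xi,\eta]+o(1)$$

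in probability.

For $y\ne y_0$, the supremum defining (3.1) has a unique maximizer, namely the value of $\Delta$ when $Y_1=y$. The difference quotient in $t$ of the terminal data is bounded. It converges to $\psi$ of that maximizer, locally uniformly off $y_0$. Since $Y_1$ has no atom, the linear equation for differences gives

$$\Psi^{\theta_\kappa+t\psi}[\xi,\eta]=\min\Psi+t\,\mathbb E\psi(\Delta)+o(t).$$

Evaluate the preceding inequality at $\mathbf J_N$. Let $N\to\infty$, and then let $t\to0$ from both sides. We obtain $M^{-1}\sum_\nu\psi(\Delta^\nu)\to\mathbb E\psi(\Delta)$ in probability.

## Appendix C: A convexity inequality for the wedge

We prove (6.1) and (7.2). The variables, the sign conditions, and the upper bound on the tail integral $\Theta$ below follow the method of Refs. [14,15]. The additional ingredient is a lower bound on $\Theta$, which uses the flat initial density.

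### 1. Reduction and notation

Put $x=y-y_0+\frac h2\int_q^1\xi$. Then

$$\bar\varphi=u(q,x)+\frac h2(y-y_0)+\frac{h^2}8\int_q^1\xi,\qquad \bar P=r(q,x).$$

Here $u$ solves the PPDE with terminal value $h|x|/2$, and $r$ solves the Fokker–Planck equation with drift $\xi u'$ and $r(0,\cdot)=1$. Both functions are even. In this Appendix $m=u'$, $\chi=u''$, and $x\ge0$.

Assume first that $\xi$ is a step function and that the terminal value is $\beta^{-1}\ln\cosh(\beta hx/2)$, with $\beta\ge\max\xi$. Then $\chi>0$ decays exponentially, its derivatives are bounded by multiples of $\chi$, and $\ln r$ has bounded derivatives. This justifies the maximum principles and partial integrations below. Define

$$k=\xi\chi,\qquad z=-\frac{\chi'}{2\chi},\qquad j=z'-k,\qquad v=\xi m-\frac{r'}r,\qquad l=z-\frac{r'}r,$$
$$e_1=zj-j',\qquad e_2=2zj+j'.$$

### 2. Sign conditions

Let $\mathcal L=-\partial_q-\frac12\partial_x^2+(2z-\xi m)\partial_x$. Along a plateau, differentiation of the PPDE gives

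$$\mathcal Lz=2kz,\qquad \mathcal Lj=-(k+2j)j,$$
$$\mathcal Le_1=-(k+5j)e_1+3zj^2,\qquad \mathcal Le_2=-4(k+2j)e_2+12(k+j)zj.$$

At $q=1$ we have $j=(\beta-\xi)\chi$. Passing a jump of size $\delta$ backward adds $\delta\chi$ to $j$, adds $3\delta z\chi$ to $e_1$, and leaves $e_2$ unchanged. The functions $z,e_1,e_2$ vanish at $x=0$. The maximum principle therefore gives

$$j\ge0,\qquad z\ge\xi m,\qquad -2zj\le j'\le zj,\tag{C1}$$

and $z>0$ for $x>0$.

In the forward direction, $v$ solves $\dot v=\frac12v''-vv'$ along plateaus and gains $\delta m$ at jumps. Since $m,\chi\ge0$ and $\chi'\le0$, we get $v,v'\ge0$ and $v''\le0$. The equation for $r'$ has the source $-\xi\chi'r\ge0$, so $r'\ge0$. Thus $0\le v\le\xi m\le h\xi/2$. As $\bar V=v+h\xi/2$, this proves (6.1).

We also have $k'=-2zk$, and so $(k+z^2)'=2zj\ge0$. It follows that

$$0\le l\le z,\qquad l'=j+v',\qquad v'\le v'(0)\le k(0)\le k+z^2.\tag{C2}$$

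### 3. An identity for $I_2$

Let $\omega\propto r\chi^2$ be normalized on $x\ge0$, and denote its averages by $\langle\cdot\rangle$. Put

$$a=2z^2-k,\qquad \bar a=\langle a\rangle=\frac{I_1}{2I_0},\qquad \bar\jmath=\langle j\rangle,\qquad K=j+\tfrac12(l^2-v'-k-z^2).$$

Then $I_3=4I_0\langle z^2\rangle$ and $I_2=I_0\langle T\rangle$, where

$$T=(4z^2-2k-2j)^2-48kz^2+6k^2.$$

Write $\mathcal Sf=(\omega f)'/\omega=f'-(3z+l)f$ and $g=(3z-l)/2$. Using $a'=z(6k+4j)$, direct substitution gives

$$K-2a=\mathcal Sg,\qquad \tfrac12T-2ze_1-a(j+K)=\mathcal S\big(\tfrac12a'-ag\big).\tag{C3}$$

Both right sides have mean zero.

Define $\Theta(x)=\int_x^\infty\omega\,(a-\bar a)$ and $Q=z\omega-\Theta$. Both vanish at $0$ and at $\infty$. Since $a$ increases, $\Theta\ge0$. The covariance of $a$ with a function $f$ equals $\int\Theta f'$. Furthermore,

$$(j+K)'=2j'+ll'-\tfrac12v''-zj\ge(z+l)j-2e_1.$$

Thus (C3) yields

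$$\frac{I_2}{2I_0}\ge2\bar a^2+\bar a\bar\jmath+\int_0^\infty\big[2Qe_1+\Theta(z+l)j\big]dx.\tag{C4}$$

### 4. Bounds on the tail integral

We have

$$Q'=\omega\,(j-z^2-zl-\bar a).$$

The bracket is nonincreasing by (C1) and (C2). Hence $Q\ge0$. Integration over the half-line also gives

$$\bar\jmath-\bar a=\langle z^2+zl\rangle\ge\langle z^2\rangle.\tag{C5}$$

The hypothesis of (7.2) is $2\bar a<k(0)$. We show that it implies $\Theta\ge z\omega/3$. Indeed, $(\Theta-z\omega/3)'=\omega b$, where

$$b=\tfrac13(2k-j)+\bar a-z^2+\tfrac13zl.$$

By (C1) and (C2),

$$b'\le z\Big[-\tfrac23(2k-j)-\tfrac43(k+j)+\tfrac13z^2\Big].$$

At a zero of $b$ we have $\frac13(2k-j)\ge\frac23z^2-\bar a$. For $x>0$ this gives

$$b'\le z\,(2\bar a-k-z^2)\le z\,(2\bar a-k(0))<0.$$

So $b$ can change sign only from positive to negative. Since $\Theta-z\omega/3$ vanishes at both ends, it is nonnegative.

### 5. Conclusion

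In (C4), use $2\int Qe_1\ge\frac13\int Qe_1=\frac13\int(zQ+Q')j$. The integral in (C4) is then at least

$$\int_0^\infty j\Big[\tfrac13\omega(j-\bar a)+\tfrac23z\Theta+l\big(\Theta-\tfrac13z\omega\big)\Big]dx\ge\tfrac13\big(\bar\jmath^{\,2}-\bar a\bar\jmath\big).$$

With $d=\bar\jmath-\bar a$, and using (C5), we obtain

$$\frac{I_2}{2I_0}\ge\tfrac13d^2+\tfrac43d\,\bar a+3\bar a^2\ge\tfrac5{27}d^2\ge\tfrac16\langle z^2\rangle^2.$$

This is (7.2).

For general $\xi$, approximate from below in $L^1$ by step functions with the same value at $q$, and let $\beta\to\infty$. The fields converge locally uniformly with their derivatives, and $r\le1$. The functions $\chi\ge0$ all have integral $h$, so they converge in $L^1$. Their higher derivatives are uniformly bounded by (P1), so by interpolation they converge in $H^2$ as well. Hence $I_0,\dots,I_3$ converge. The hypothesis of (7.2) is a strict inequality, so (6.1) and (7.2) both pass to the limit.
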